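\documentclass{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title[Failure of backward uniqueness]{Failure of backward uniqueness for mean curvature flow of entire graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether an entire graph moving by curve shortening flow is determined by its position at a later time. We show that it never is: every entire solution is joined, at any prescribed time, by uncountably many others. In particular, in every dimension there is a smooth nonflat mean curvature flow of entire graphs which becomes a hyperplane in finite time. The proof uses an evolving potential function, as does work of R. Hamilton and H. Yin on the Ricci flow. The main tool is an estimate for potentials with rapidly oscillating initial values.
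\end{abstract}

\section{Introduction}\label{S_Intro}

Let $u(x,t)$ be a smooth function on $\Real\times[0,\infty)$. Its graph moves by mean curvature flow, also called curve shortening flow in this dimension, if
\begin{equation}\label{eqn_csf}
u_t=\frac{u_{xx}}{1+u_x^2}.
\end{equation}
We call such a $u$ an \emph{entire solution}. By the work of Ecker and Huisken \cite{EH}, every smooth function on $\Real$ is the initial value of an entire solution, however fast it grows. Chou and Zhu \cite{CZ} showed that this solution is unique; see also \cite{BBL,DS}. Thus the past determines the future with no condition at infinity, and one would like to know whether the future determines the past. Huang \cite{Hu} and Lee and Ma \cite{LM} proved backward uniqueness for complete mean curvature flows with bounded second fundamental form, following Kotschwar's theorem \cite{Ko} for the Ricci flow. More recently, Daniels-Holgate and Hershkovits \cite{DH} treated closed flows with asymptotically conical singularities. As far as we know, it has remained open whether backward uniqueness holds for complete smooth flows without a curvature bound, even for entire graphs in the plane, and even when one of the two flows is a fixed line.

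There is some reason to expect that it does. For the heat equation the two kinds of uniqueness go together. Tychonoff's example \cite{Ty} destroys both, and both hold for nonnegative solutions by Widder's representation \cite{Wi}. For (\ref{eqn_csf}) they come apart, and backward uniqueness fails at every solution.

\begin{thm}\label{thm_main}
Let $v$ be an entire solution, let $T>0$, and let $I$ be a compact interval of positive length. There is $\delta>0$ such that for every $\varphi\in C^\infty(I)$ with
\begin{equation*}
\int_I\abs{\varphi(x)-v(x,0)}dx<\delta
\end{equation*}
there is an entire solution $u$ satisfying

1) $u(\cdot,0)=\varphi$ on $I$;

2) $u(\cdot,t)\equiv v(\cdot,t)$ for all $t\geq T$;

3) $u(\cdot,t)\not\equiv v(\cdot,t)$ for all $0\leq t<T$.
\end{thm}

Taking $v=0$, we find that any compact piece of a graph belongs to an entire graph which is flattened in finite time.

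\begin{cor}\label{cor}
There is an absolute constant $C$ with the following property. If $\varphi\in C^\infty([-a,a])$ and
\begin{equation*}
T>\max\Big\{a^2,\ C\int_{-a}^a\abs{\varphi}dx\Big\},
\end{equation*}
then $\varphi$ extends to the initial value of an entire solution which vanishes identically at time $t$ if and only if $t\geq T$. Consequently, for every $n\geq1$ there is a smooth mean curvature flow $M_t\subset\Real^{n+1}$, $t\geq 0$, of entire graphs such that $M_t$ is a hyperplane if and only if $t\geq T$.
\end{cor}

Our use of a potential resembles Hamilton's method of potential functions \cite{Ha}, in the form that Yin \cite{Yin} gave it for the Ricci flow on noncompact surfaces. Yin finds the potential at $t=0$ only and then carries it along by a parabolic equation, since solving for it at each time would leave a harmonic function undetermined. A growth estimate for the potential then makes a maximum principle available. We also evolve a potential, with the height in place of the curvature. If $u$ is an entire solution and $c\in\Real$, then
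\begin{equation*}
U(x,t)=c+\int_0^xu(y,t)dy+\int_0^t\arctan u_x(0,s)ds
\end{equation*}
satisfies $U_x=u$ and
\begin{equation}\label{eqn_pot}
U_t=\arctan U_{xx}.
\end{equation}
This equation was used for forward uniqueness in \cite{BBL}. We call a smooth solution of (\ref{eqn_pot}) on $\Real\times[0,\infty)$ an \emph{entire potential}. Its $x$-derivative is an entire solution, and by \cite{EH} every smooth function is the initial value of an entire potential. The growth estimate comes for free, because
\begin{equation}\label{eqn_speed}
\abs{U_t}<\frac\pi2.
\end{equation}

We need the maximum principle in the following form. A solution on a closed region is understood to be continuous there, and $C^2$ in $x$ and $C^1$ in $t$ in the interior.

\begin{thm}\label{thm_maximum}
(a) Let $\sigma:[x_1,x_2]\to[0,s']$ be continuous, and let $U,W$ solve (\ref{eqn_pot}) on
\begin{equation*}
D=\{(x,t):x_1\leq x\leq x_2,\ \sigma(x)\leq t\leq s'\}.
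\end{equation*}
Then $\abs{U-W}$ attains its maximum at a point where $t=\sigma(x)$ or $x\in\{x_1,x_2\}$.

(b) If $U,W$ are entire potentials and $\abs{U-W}\leq\delta$ on $\Real$ at some time, then the same holds at all later times.
\end{thm}

The new observation is that an initial potential of the form $B+\frac\pi2\tau\sin\Phi$, with $\Phi'$ large, forces $U(x,\tau(x))$ to be close to $B(x)$. Initial values can therefore imitate arbitrary boundary values on the expanding region $\{t\geq\tau(x)\}$. We use these boundary values to steer $U$ towards the potential of $v$. The imitation is not exact, so the error is corrected farther out and at a later time, and this is repeated infinitely often before time $T$.

The paper has three more sections. Section \ref{S_Estimate} proves the maximum principle and the estimate for oscillating potentials. In Section \ref{S_Control} we solve (\ref{eqn_pot}) on a rectangle with prescribed initial and final values. Theorem \ref{thm_main} and Corollary \ref{cor} are proved in the last section.

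\section{An estimate of the potential function}\label{S_Estimate}

Our aim in this section is the following estimate.

\begin{thm}\label{thm_pin}
Let $U$ be an entire potential, and let $x_0,m\in\Real$, $s\geq0$ and $0<\ell\leq\eps$. Suppose that on $[x_0-\ell,x_0+\ell]$ we have
\begin{equation*}
\Big|U(x,0)-m-\frac\pi2 s\sin\Phi(x)\Big|\leq\eps
\end{equation*}
for some $C^1$ function $\Phi$ with $\Phi'\geq2\pi/\ell$. Then
\begin{equation}\label{eqn_pin}
\abs{U(x_0,s)-m}\leq(2+s)\eps.
\end{equation}
If moreover $\sin\Phi(x_0)=1$, then
\begin{equation}\label{eqn_wall}
\Big|U(x_0,t)-m-\frac\pi2(s-t)\Big|\leq(2+s)\eps\qquad\mbox{for }0\leq t\leq s.
\end{equation}
\end{thm}

\begin{rem}
Nothing is assumed outside $[x_0-\ell,x_0+\ell]$. Hence (\ref{eqn_wall}) shields one side of $x_0$ from the initial values on the other side, until time $s$ and up to an error of order $\eps$.
\end{rem}

\begin{rem}
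In the typical case the graph of $U_x(\cdot,0)$ consists of tall thin fingers, pointing alternately up and down, each of area about $\pi s$. That such fingers survive for a time proportional to their area appears in an example of Colding and Minicozzi \cite{CM}, and underlies the delayed regularity of Sobnack and Topping \cite{ST}. What we use is that they leave a prescribed potential behind.
\end{rem}

We first establish the maximum principle.

\begin{proof}[Proof of Theorem \ref{thm_maximum}]
(a) Let $M$ be the maximum of $U-W$ over the stated part of the boundary. If $U-W>M$ somewhere in $D$, then by continuity this happens at a point with $t<s'$. For small $\eta>0$, the function $U-W-\eta/(s'-t)$ then attains its maximum over $D\cap\{t<s'\}$ at an interior point. There $U_{xx}\leq W_{xx}$ and $U_t>W_t$, contradicting (\ref{eqn_pot}). The same argument applies to $W-U$.

(b) We may assume that the given time is $0$. By (\ref{eqn_speed}), $Z=U-W$ is bounded on $\Real\times[0,s']$ for each $s'$. It satisfies $Z_t=aZ_{xx}$ with $0<a\leq1$. For $\eta>0$, the function $Z-\eta(x^2+3t)$ attains its maximum on this strip. If it did so at a positive time, we would have $3\eta\leq Z_t=aZ_{xx}\leq2\eta$ there. Hence $Z\leq\delta+\eta(x^2+3t)$. Let $\eta\to0$ and exchange $U$ and $W$.
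\end{proof}

The proof of (a) gives the one-sided statement for $U-W$ as well, and we use this next.

\begin{proof}[Proof of Theorem \ref{thm_pin}]
Since $\Phi'\geq2\pi/\ell$, there are points $x_1\in[x_0-\ell,x_0]$ and $x_2\in[x_0,x_0+\ell]$ with $\sin\Phi(x_i)=-1$. The function
\begin{equation*}
W(x,t)=m+\frac\pi2s+\eps+\frac{\eps^2-(x-x_0)^2}{2\eps}-t\arctan\frac1\eps
\end{equation*}
solves (\ref{eqn_pot}), and $W(\cdot,0)\geq U(\cdot,0)$ on $[x_1,x_2]$. For $0\leq t\leq s$, (\ref{eqn_speed}) gives
\begin{equation*}
U(x_i,t)\leq m-\frac\pi2(s-t)+\eps\leq m+\frac\pi2(s-t)+\eps\leq W(x_i,t).
\end{equation*}
Therefore $U\leq W$ on $[x_1,x_2]\times[0,s]$. Since $\arctan(1/\eps)\geq\frac\pi2-\eps$, we obtain
\begin{equation}\label{eqn_upper}
U(x_0,t)\leq m+\frac\pi2(s-t)+(2+s)\eps\qquad\mbox{for }0\leq t\leq s.
\end{equation}
The potential $-U$ satisfies the hypothesis with $-m$ and $\Phi+\pi$. Applying (\ref{eqn_upper}) at $t=s$ to both $U$ and $-U$ proves (\ref{eqn_pin}).

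If $\sin\Phi(x_0)=1$, then (\ref{eqn_speed}) gives $U(x_0,t)\geq m+\frac\pi2(s-t)-\eps$. Together with (\ref{eqn_upper}), this proves (\ref{eqn_wall}).
\end{proof}

\section{The equation $U_t=\arctan U_{xx}$ with prescribed final value}\label{S_Control}

Throughout this section we fix an entire potential $V$ and numbers $b,T>0$. Constants may depend on all three.

\begin{thm}\label{thm_control}
Let $0\leq s<s'\leq T$. There is $\delta>0$ such that, for every $z\in C^\infty(\Real)$ with $\abs z\leq\delta$, equation (\ref{eqn_pot}) has a solution $W$ on $[-b,b]\times[s,s']$ with
\begin{equation*}
W(\cdot,s)=V(\cdot,s)+z,\qquad W(\cdot,s')=V(\cdot,s').
\end{equation*}
\end{thm}

No boundary condition is imposed at $x=\pm b$. Statements of this kind are familiar in control theory, and our iteration over shrinking time intervals is like those of \cite{LTT,ACU}. We give the proof because it matters that $z$ is small only in the sup norm.

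Besides the standard linear estimates in \cite{LSU}, we use two published results. The first is null controllability with an explicit cost. It is contained in \cite{DFGZ} and rests on the Carleman estimates of Fursikov and Imanuvilov \cite{FI}.

\begin{thm}[\cite{DFGZ}]\label{thm_linear}
Let $J$ be a bounded open interval, $\omega\subset J$ a nonempty open set, and $M>0$. There is $C=C(J,\omega,M,T)$ with the following property. Let $0<h\leq T$, let $c$ be measurable on $J\times(0,h)$ with $\abs c\leq M$, and let $z_0\in L^2(J)$. Then there is $g$, vanishing outside $\omega\times(0,h)$, with $\norm g_{L^2}\leq e^{C/h}\norm{z_0}_{L^2}$, such that the solution of
\begin{equation*}
z_t=z_{yy}+cz_y+g,\qquad z|_{\partial J}=0,\qquad z(\cdot,0)=z_0
\end{equation*}
satisfies $z(\cdot,h)=0$.
\end{thm}

The second is a special case of Y. Wang's theorem on small perturbation solutions.

\begin{thm}[\cite{Wa}]\label{thm_Wang}
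Let $F(r,x,t)$ be smooth on $\Real\times[-1,1]\times[-1,0]$, with $F_r>0$ and $F(0,x,t)=0$, and let $0<\alpha<1$. There are $\mu,C>0$ such that every smooth solution of $Z_t=F(Z_{xx},x,t)$ on $[-1,1]\times[-1,0]$ with $\abs Z\leq\mu$ satisfies
\begin{equation*}
\norm{Z(\cdot,0)}_{C^{2,\alpha}([-1/4,1/4])}\leq C.
\end{equation*}
\end{thm}

The function $V+Z$ solves (\ref{eqn_pot}) exactly when
\begin{equation}\label{eqn_Z}
Z_t=\arctan(V_{xx}+Z_{xx})-\arctan V_{xx}=AZ_{xx}+Q(Z_{xx},x,t),
\end{equation}
where $A=(1+V_{xx}^2)^{-1}$, and $Q(r,x,t)$ is $r^2$ times a smooth function. Write $\norm{\cdot}$ for the norm of $C^{2,1/2}([-b,b])$. Write $\abs{\cdot}_{1/2}$ and $\abs{\cdot}_{5/2}$ for the parabolic H\"older norms of order $1/2$ and $5/2$.

\begin{lem}\label{lem_step}
There is $\Lambda>0$ with the following property. Let $0\leq s<s+h\leq T$ and $K=e^{\Lambda/h}$. If $\norm{z_0}\leq K^{-1}$, then (\ref{eqn_Z}) has a solution $Z$ on $[-b,b]\times[s,s+h]$ with $\abs Z_{5/2}<\infty$ and
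\begin{equation*}
Z(\cdot,s)=z_0,\qquad \abs Z\leq K\norm{z_0},\qquad \norm{Z(\cdot,s+h)}\leq K\norm{z_0}^2.
\end{equation*}
\end{lem}

\begin{proof}
Below, $C$ denotes constants independent of $s$, $h$ and $z_0$. Extend $z_0$ to a function supported in $[-b-1,b+1]$ whose $C^{2,1/2}$ norm is at most $C\norm{z_0}$.

(1) We first solve the linear equation $z_t=Az_{xx}$. The function
\begin{equation*}
y(x,t)=\int_0^xA(\xi,t)^{-1/2}d\xi
\end{equation*}
is a diffeomorphism of $\Real$ for each $t$. In the coordinates $(y,t)$ the equation becomes $z_t=z_{yy}+cz_y$ with $c$ smooth. Choose $L$ so that $\abs y<L$ whenever $\abs x\leq b+2$ and $0\leq t\leq2T$.

Apply Theorem \ref{thm_linear} on the time interval $[s,s+h]$, with $J=(-L-1,L+1)$ and $\omega=(L,L+1)$. Extend $z$ and $g$ by zero to $s+h\leq t\leq s+T$. The energy inequality bounds $\norm{z(\cdot,t)}_{L^2(J)}$ by $e^{C/h}\norm{z_0}$ for all $t\in[s,s+T]$. Since $g=0$ where $\abs x\leq b+2$, the local estimates up to the initial time give
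\begin{equation}\label{eqn_z}
\abs z_{5/2}\leq e^{C/h}\norm{z_0}\qquad\mbox{on }[-b-1,b+1]\times[s,s+T].
\end{equation}

(2) We now correct for the nonlinear term. Let $\chi(x)$ be a cut-off function equal to $1$ on $[-b,b]$ and supported in $(-b-1,b+1)$. Let $\tilde A>0$ be smooth, equal to $A$ for $\abs x\leq b+1$ and to $1$ for $\abs x\geq b+2$. On $\Real\times[s,s+T]$ consider
\begin{equation*}
w_t=\tilde Aw_{xx}+\chi\,Q(z_{xx}+w_{xx},x,t),\qquad w(\cdot,s)=0.
\end{equation*}
For functions $r,r'$ with $\abs r_{1/2},\abs{r'}_{1/2}\leq1$ we have
\begin{equation*}
\abs{\chi Q(r)-\chi Q(r')}_{1/2}\leq C\big(\abs r_{1/2}+\abs{r'}_{1/2}\big)\abs{r-r'}_{1/2},
\end{equation*}
and $Q(0)=0$. By the Schauder estimate for the Cauchy problem and the contraction principle, there is a solution with $\abs w_{5/2}\leq C\abs z_{5/2}^2$, provided that $\abs z_{5/2}\leq1/C$.

The sum $Z=z+w$ solves (\ref{eqn_Z}) for $\abs x\leq b$. It equals $z_0$ at time $s$, and it equals $w$ at time $s+h$. By (\ref{eqn_z}) and $h\leq T$, the lemma holds for $\Lambda$ large enough.
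\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_control}]
Put $s_1=(s+s')/2$, and for $j\geq1$ put
\begin{equation*}
h_j=\frac{s'-s_1}{2}\Big(\frac23\Big)^j,\qquad s_{j+1}=s_j+h_j,\qquad K_j=e^{\Lambda/h_j}.
\end{equation*}
Then $s_j\to s'$ and $K_{j+1}=K_j^{3/2}$.

On $[s,s_1]$, let $W$ be the entire potential starting at time $s$ from $V(\cdot,s)+z$. By Theorem \ref{thm_maximum}(b), $Z=W-V$ satisfies $\abs Z\leq\delta$. Cover $[-b,b]$ by finitely many small intervals, and apply Theorem \ref{thm_Wang} with $\alpha=3/4$ to (\ref{eqn_Z}) after parabolic rescaling. For small $\delta$, this bounds $Z(\cdot,s_1)$ in $C^{2,3/4}([-b,b])$ by a constant independent of $z$ and $\delta$. By interpolation with $\abs Z\leq\delta$, we can fix $\delta$ so small that $\norm{Z(\cdot,s_1)}\leq K_1^{-2}$.

Suppose that $Z$ is defined on $[-b,b]$ up to time $s_j$, and that $\norm{Z(\cdot,s_j)}\leq K_j^{-2}$. Lemma \ref{lem_step} continues it to time $s_{j+1}$, with
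\begin{equation*}
\abs Z\leq K_j^{-1}\ \mbox{ for }s_j\leq t\leq s_{j+1},\qquad\norm{Z(\cdot,s_{j+1})}\leq K_j^{-3}=K_{j+1}^{-2}.
\end{equation*}
The derivative $Z_{xx}$ is continuous across $t=s_j$, and hence so is $Z_t$, by (\ref{eqn_Z}). By induction we obtain a solution for all $t<s'$, and it tends to $0$ uniformly as $t\to s'$. Then $W=V+Z$ has the required properties.
\end{proof}

\section{Proof of the main theorem and the corollary}\label{S_Proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By translation and parabolic rescaling we may assume that $I=[-1,1]$. Let $V$ be an entire potential with $V_x=v$. For $k\geq0$ put
\begin{equation*}
t_k=(1-2^{-k})T,\qquad r_k=10k.
\end{equation*}
Let $\delta_k$ be given by Theorem \ref{thm_control} for $b=r_{k+1}$, $s=t_k$ and $s'=t_{k+1}$. We may assume that $\delta_0\leq1$ and that $\delta_k$ decreases to $0$. Set
\begin{equation*}
C_0=2+T,\qquad\eps_k=\frac{\delta_{k+1}}{2C_0}.
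\end{equation*}

We prove the theorem with $\delta=\delta_0$. By the hypothesis on $\varphi$, there is $z_0\in C^\infty(\Real)$, supported in $[-2,2]$, with $\abs{z_0}\leq\delta_0$ and $z_0'=\varphi-v(\cdot,0)$ on $I$.

(1) \emph{The form of the initial value.} Fix a smooth even function $\tau$, nondecreasing in $\abs x$, with
\begin{equation*}
\tau(x)=t_k\qquad\mbox{for }r_k\leq\abs x\leq r_k+9.
\end{equation*}
Fix smooth functions $\psi_k\geq0$ with $\psi_k=0$ for $\abs x\leq r_k+5$ and $\psi_k=1$ for $\abs x\geq r_k+6$. The initial potential will be
\begin{equation*}
f=B+\frac\pi2\tau\sin\Phi,
\end{equation*}
where
\begin{equation*}
B(x)=V(x,\tau(x))+z_0(x)+\sum_{k\geq0}\beta_k(x),\qquad\Phi(x)=\int_0^x\sum_{k\geq0}N_k\psi_k(y)\,dy.
\end{equation*}
Here $N_k>0$, and $\beta_k$ is smooth with compact support in $\{r_k+9<\abs x<r_{k+1}\}$. Both sums are locally finite, so $f$ is smooth. We choose the parameters in the order $\beta_0,N_0,\beta_1,N_1,\dots$.

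The rule for $N_k$ is as follows. Once $\beta_0,\dots,\beta_k$ are chosen, $B$ is known for $\abs x\leq r_{k+1}+9$. Take $0<\ell_k\leq\eps_{k+1}$ so small that on this interval
\begin{equation*}
\abs{B(x)-B(y)}+\frac\pi2\abs{\tau(x)-\tau(y)}\leq\eps_{k+1}\qquad\mbox{whenever }\abs{x-y}\leq\ell_k,
\end{equation*}
and put $N_k=2\pi/\ell_k$.

Let $r_k+7\leq\abs x\leq r_{k+1}+8$, and let $U$ be any entire potential whose initial value equals $f$ on $[x-1,x+1]$. Theorem \ref{thm_pin} applies at $x$ with $m=B(x)$, $s=\tau(x)$, $\ell=\ell_k$ and $\eps=\eps_{k+1}$. It gives
\begin{equation}\label{eqn_A}
\abs{U(x,\tau(x))-B(x)}\leq C_0\eps_{k+1}
\end{equation}
and, if $\sin\Phi(x)=1$,
\begin{equation}\label{eqn_B}
\Big|U(x,t)-B(x)-\frac\pi2(\tau(x)-t)\Big|\leq C_0\eps_{k+1}\qquad\mbox{for }0\leq t\leq\tau(x).
\end{equation}

(2) \emph{The choice of $\beta_k$.} Let $\mathcal U_k$ be the set of entire potentials whose initial value equals $f$ for $\abs x\leq r_k+5$. This set is nonempty, and it depends only on the $\beta_j$ and $N_j$ with $j<k$. We will arrange by induction that
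\begin{equation}\label{eqn_ind}
\abs{U(x,t_k)-V(x,t_k)}\leq\delta_k\qquad\mbox{for all }U\in\mathcal U_k\mbox{ and }\abs x\leq r_k+2.
\end{equation}
This holds for $k=0$, because $f=V(\cdot,0)+z_0$ for $\abs x\leq9$.

Assume (\ref{eqn_ind}) for some $k$. If $k=0$, we already have $z_0$. If $k\geq1$, pick any $U^k\in\mathcal U_k$ and put
\begin{equation*}
z_k=\chi_k\big(U^k(\cdot,t_k)-V(\cdot,t_k)\big).
\end{equation*}
Here $0\leq\chi_k\leq1$ is smooth, equal to $1$ for $\abs x\leq r_k+1$ and to $0$ for $\abs x\geq r_k+2$. In both cases $\abs{z_k}\leq\delta_k$. Theorem \ref{thm_control} provides a solution $W_k$ on $[-r_{k+1},r_{k+1}]\times[t_k,t_{k+1}]$ with
\begin{equation*}
W_k(\cdot,t_k)=V(\cdot,t_k)+z_k,\qquad W_k(\cdot,t_{k+1})=V(\cdot,t_{k+1}).
\end{equation*}

The function $(W_k-V)(x,\tau(x))$ is continuous for $r_k+9\leq\abs x\leq r_{k+1}$, and it vanishes at the endpoints of these two intervals. We take for $\beta_k$ a smooth approximation of it with compact support in their interior, so that
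\begin{equation}\label{eqn_beta}
\abs{B(x)-W_k(x,\tau(x))}\leq\eps_k\qquad\mbox{for }r_k+9\leq\abs x\leq r_{k+1}.
\end{equation}
The rule in (1) then gives $N_k$, and this determines $\mathcal U_{k+1}$.

(3) \emph{The induction step.} Let $U\in\mathcal U_{k+1}$ and $\sigma(x)=\max\{\tau(x),t_k\}$. We claim that
\begin{equation}\label{eqn_claim}
\abs{U-W_k}(x,\sigma(x))\leq2C_0\eps_k\qquad\mbox{for }\abs x\leq r_{k+1}.
\end{equation}
If $k=0$ and $\abs x\leq9$, the left side is zero. Three cases remain.

(3.1) Let $k\geq1$ and $\abs x\leq r_k+1$. Since $N_{k-1}\geq2\pi$, there are points $p_+\in[r_k+1,r_k+2]$ and $p_-\in[-r_k-2,-r_k-1]$ with $\sin\Phi(p_\pm)=1$. Apply (\ref{eqn_B}), with $k-1$ in place of $k$, to both $U$ and $U^k$. This gives
\begin{equation*}
\abs{U-U^k}(p_\pm,t)\leq2C_0\eps_k\qquad\mbox{for }0\leq t\leq t_k.
\end{equation*}
The two potentials agree on $[p_-,p_+]$ at $t=0$. By Theorem \ref{thm_maximum}(a), the same bound holds on $[p_-,p_+]\times[0,t_k]$. Since $\sigma(x)=t_k$ and $W_k(x,t_k)=U^k(x,t_k)$, the claim follows.

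(3.2) Let $k\geq1$ and $r_k+1\leq\abs x\leq r_k+9$. Here $\sigma(x)=\tau(x)=t_k$ and $B(x)=V(x,t_k)$. Estimate (\ref{eqn_A}), with index $k-1$ or $k$, gives $\abs{U-V}(x,t_k)\leq C_0\eps_k$. If $\abs x\leq r_k+2$, the same estimate for $U^k$ gives $\abs{z_k(x)}\leq C_0\eps_k$, and otherwise $z_k(x)=0$. Adding the two bounds proves the claim.

(3.3) Let $r_k+9\leq\abs x\leq r_{k+1}$. Here $\sigma(x)=\tau(x)$, and the claim follows from (\ref{eqn_A}) and (\ref{eqn_beta}).

Now apply Theorem \ref{thm_maximum}(a) on the region
\begin{equation*}
\{(x,t):\abs x\leq r_{k+1},\ \sigma(x)\leq t\leq t_{k+1}\}.
\end{equation*}
Its vertical sides are single points on the graph of $\sigma$, because $\sigma(\pm r_{k+1})=t_{k+1}$. So (\ref{eqn_claim}) bounds $\abs{U-W_k}$ on the whole region. At the top we get
\begin{equation*}
\abs{U-V}(x,t_{k+1})\leq2C_0\eps_k=\delta_{k+1}\qquad\mbox{for }\abs x\leq r_{k+1}.
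\end{equation*}
For $r_{k+1}\leq\abs x\leq r_{k+1}+2$ we have $\tau(x)=t_{k+1}$ and $B(x)=V(x,t_{k+1})$, so the same bound follows from (\ref{eqn_A}). This is (\ref{eqn_ind}) for $k+1$.

(4) \emph{Conclusion.} The induction defines $f$ on all of $\Real$. Let $U$ be the entire potential with initial value $f$, and let $u=U_x$. On $I$ we have $u(\cdot,0)=v(\cdot,0)+z_0'=\varphi$, which is 1).

The potential $U$ belongs to every $\mathcal U_k$, and it is continuous on $\Real\times[0,\infty)$. Letting $k\to\infty$ in (\ref{eqn_ind}) gives $U(\cdot,T)=V(\cdot,T)$. By Theorem \ref{thm_maximum}(b), $U=V$ for all $t\geq T$, which gives 2).

Finally, let $t<T$ and choose $k\geq1$ with $t_k>t$. Take $p,q\in[r_k+1,r_k+2]$ with $\sin\Phi(p)=1$ and $\sin\Phi(q)=-1$. Applying (\ref{eqn_speed}) first to $U$ and then to $V$, we find
\begin{equation*}
U(p,t)\geq f(p)-\frac\pi2t=V(p,t_k)+\frac\pi2(t_k-t)>V(p,t).
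\end{equation*}
In the same way $U(q,t)<V(q,t)$. Thus $(U-V)(\cdot,t)$ is not constant, which gives 3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\delta$ be the constant of Theorem \ref{thm_main} for the zero solution, time $1$ and the interval $[-1,1]$. Put $C=1/\delta$. Given $\varphi$ and $T$ as in the corollary, let $\lambda=\sqrt T>a$. Extend $\varphi$ smoothly to $[-\lambda,\lambda]$ so that its $L^1$ norm remains less than $\delta T$. Then $\lambda^{-1}\varphi(\lambda x)$ has $L^1$ norm less than $\delta$ on $[-1,1]$. If $\tilde u$ is the solution that the theorem provides for this function, then
\begin{equation*}
u(x,t)=\lambda\,\tilde u(x/\lambda,t/\lambda^2)
\end{equation*}
is the required solution.

For the last statement, let $M_t$ be the graph of $(x_1,\dots,x_n)\mapsto u(x_1,t)$. This is a mean curvature flow, and it is a hyperplane for $t\geq T$. If $u(\cdot,t)$ were affine for some $t<T$, then $u$ would be stationary from time $t$ on, by forward uniqueness. It would then vanish at time $t$, which is not the case.
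\end{proof}

\begin{rem}
An area term in Corollary \ref{cor} is necessary. By (\ref{eqn_speed}), the integral $\int_{-a}^au\,dx=U(a,t)-U(-a,t)$ changes at a rate less than $\pi$. Hence $u(\cdot,T)\equiv0$ forces $\pi T>\big|\int_{-a}^a\varphi\,dx\big|$.
\end{rem}

\begin{rem}
The proof uses both the upper and the lower bound in (\ref{eqn_speed}). The potential of a Ricci flow on a surface has no such two-sided bound on its speed. Our argument therefore does not decide whether complete Ricci flows on surfaces with unbounded curvature are unique backward in time.
\end{rem}

\end{document}
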